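\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,a4wide}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}{Lemma}[section]

\newcommand{\C}{\mathbb C}
\newcommand{\p}{\mathfrak p}
\newcommand{\kk}{\mathfrak k}
\newcommand{\m}{\mathfrak m}
\newcommand{\q}{\mathfrak q}
\newcommand{\z}{\mathsf z}
\newcommand{\D}{\mathcal D}
\newcommand{\UU}{\mathcal U}
\newcommand{\OO}{\mathcal O}
\newcommand{\CC}{\mathcal C}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\ad}{\operatorname{ad}}

\title{Prime and primitive ideals for Lie algebras\\ of Hamiltonian vector fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We classify the prime and primitive ideals of the enveloping algebra of the Poisson Lie algebra of polynomials in $2m$ variables, and of Cartan's simple Lie algebra $H_{2m}$ of Hamiltonian vector fields, for every $m\ge1$.

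For the Poisson algebra, the primitive ideals not generated by a central element correspond bijectively to finite multisets of non-trivial primitive ideals attached to finite-dimensional Lie algebras of jets. Each of them annihilates an explicit simple module supported at finitely many points. Every point carries a charge, and the ideal descends to $H_{2m}$ exactly when the charges add up to zero.
\end{abstract}

\section{Introduction}

Since simple modules over a Lie algebra can rarely be classified, Dixmier proposed to classify their annihilators, the primitive ideals of the enveloping algebra \cite{dix}. For finite-dimensional Lie algebras this programme was carried out by Dixmier, Duflo, Moeglin, Rentschler and others, see \cite{dix,duf,mr}. For Lie algebras of vector fields the classical tools are not available, as the enveloping algebras are not Noetherian \cite{sw}.

Most of the work on this problem concerns vector fields in one variable. Iyudu and Sierra \cite{is} showed that proper quotients of the enveloping algebra of the Witt algebra have polynomial growth. Petukhov and Sierra \cite{ps} described the Poisson primitive ideals and predicted that they account for all primitive ideals. Pham \cite{ph1} constructed the corresponding Dixmier map and described in \cite{ph2} the primitive ideals coming from one point. Pham and Tan \cite{ptan} settled the Virasoro algebra at non-zero central charge. Further results on ideals are in \cite{fkk,std} for the Witt algebra and in \cite{ps2} for loop algebras. For Hamiltonian vector fields there is a theory of modules induced from a point \cite{rud,bdk}, but to our knowledge the primitive ideals have not been classified even on the plane.

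Let $V=\C^{2m}$ and $A=\C[x^1,\dots,x^{2m}]$, with the bracket
$$
\{f,g\}=\pi^{ij}\,\partial_if\,\partial_jg ,
$$
where $\pi$ is a constant non-degenerate skew-symmetric matrix. We denote this Lie algebra by $\p$. The quotient $H_{2m}=\p/\C$ is the simple Lie algebra of polynomial Hamiltonian vector fields. Our results are as follows.
\begin{itemize}
\item Every prime ideal of $U(\p)$ that is not generated by a central element has finite \emph{rank} $r$, which plays the role of a number of points.
\item The prime ideals of rank $r$ are parametrised, up to permutations, by prime ideals for the direct sum of $r$ finite-dimensional Lie algebras of jets.
\item We list all primitive ideals of $U(\p)$ and $U(H_{2m})$ without repetitions, and give a simple module for each of them.
\end{itemize}

Two features of the Hamiltonian case should be mentioned. First, $H_{2m}$ has no centre, but its primitive ideals remember the value of the centre of $\p$ at each of the $r$ points. Second, the tensor modules of primitive forms stay reducible for all values of the centre, so that their constituents have to be treated in families.

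We use several ideas from earlier work. The map $\Psi$ below is the Hamiltonian counterpart of the orbit homomorphisms of \cite{ph1}. Ideals defined by vanishing on diagonals appear for the Witt algebra in \cite{fkk,std}. The module in Lemma \ref{cover} is a several-point version of the $A$-cover of Billig and Futorny \cite{bf}. The quadratic elements in Lemma \ref{regular} are modelled on their differentiators, which Pham and Timmins \cite{pt} used for the same purpose in one variable.

\section{Prime and primitive ideals for the Poisson algebra}

Put $U=U(\p)$ and let $U_+$ be its augmentation ideal. We write $T(f)$ for $f\in\p$ regarded as an element of $U$. The element $\z=T(1)$ is central. By the PBW theorem, $U$ and $U/(\z-\gamma)$, $\gamma\in\C$, are domains.

Let $\OO_r=A^{\otimes r}$ be the algebra of polynomials in $x_1,\dots,x_r\in V$. Let $I_r\subset\OO_r$ be the ideal of the big diagonal $\bigcup_{i<j}\{x_i=x_j\}$; for $r\le1$ it is the unit ideal. Define linear maps $\Theta_r:\OO_r\to U$ and $T_r:\OO_r\to U^{\otimes r}$ by
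$$
\Theta_r(f_1\otimes\dots\otimes f_r)=T(f_1)\cdots T(f_r),\qquad T_r=T^{\otimes r}.
$$
The diagonal action of $\p$ on $\OO_r$ preserves $I_r^k$, and $\Theta_r$ intertwines it with the adjoint action. Hence $U\Theta_r(I_r^k)=\Theta_r(I_r^k)U$ is a two-sided ideal. It contains $\Theta_{r+1}(I_{r+1}^k)$, because $I_{r+1}\subset I_r\otimes A$.

The \emph{rank} of a prime ideal $P\subset U$ is the least $r\ge0$ such that $\Theta_{r+1}(I_{r+1}^k)\subset P$ for some $k$. If there is no such $r$, the rank is infinite. The only prime of rank $0$ is $U_+$.

\begin{Theorem}\label{t1}
The prime ideals of $U$ of infinite rank are exactly $0$ and $(\z-\gamma)$, $\gamma\in\C$. The ideals $(\z-\gamma)$ are primitive, and $0$ is not.
\end{Theorem}

Let $\m\subset A$ be the ideal of the origin and $\kk=\C\oplus\m^2$ the isotropy subalgebra. Its quotients $\kk_s=\kk/\m^{s+1}$, $s\ge2$, are finite-dimensional, and $\kk_2=\C\oplus\mathfrak{sp}_{2m}$. We write $e(f)$ for $f\in\kk$ regarded as an element of $U(\kk)$, and put $h=e(1)$.

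Let $\D$ be the algebra of polynomial differential operators on $V$, and $\UU=\D\otimes U(\kk)$. For a multi-index $\alpha$ with $|\alpha|\ne1$ put $e_\alpha=e(x^\alpha)$. If $x^\alpha=x^i$, put $e_\alpha=\pi^{ij}\partial_j-\frac12hx^i$. Then
\begin{equation}\label{psi}
\Psi(T(f))=\sum_\alpha\frac{\partial^\alpha f}{\alpha!}\,e_\alpha
\end{equation}
defines a homomorphism $\Psi:U\to\UU$. Indeed, the right-hand side equals $X_f+h\,c(f)+j(f)$. Here $X_f=\{f,\cdot\}$, the map $c=1-\frac12x^i\partial_i$ is a derivation of $\p$, and $j(f)\in A\otimes\m^2$ is the part of $f(x+y)$ of degree at least $2$ in $y$. Taking this part of $\{f(x+y),g(x+y)\}_y$ gives the remaining identity $j(\{f,g\})=X_fj(g)-X_gj(f)+[j(f),j(g)]$.

Let $\Psi_{(s)}:U\to\D\otimes U(\kk_s)$ be the induced map and $Z_{r,s}\subset U^{\otimes r}$ the kernel of $\Psi_{(s)}^{\otimes r}$. A prime ideal of $U^{\otimes r}$ is called \emph{admissible} if it contains some $Z_{r,s}$ and does not contain $U_+^{\otimes r}$. Denote by $\Delta:U\to U^{\otimes r}$ the iterated coproduct, so that $\Delta T(f)=\sum_iT(f)^{(i)}$.

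\begin{Theorem}\label{t2}
The map $Q\mapsto\Delta^{-1}(Q)$ induces a bijection between $S_r$-orbits of admissible primes of $U^{\otimes r}$ and primes of $U$ of rank $r$. If $\Delta^{-1}(Q)$ is primitive, so is $Q$.
\end{Theorem}

To pass from $U$ to $U(\kk)$ we need some invariant operators. Let $\omega_{ij}\pi^{jk}=\delta_i^k$. On $\bigwedge V^*$, let $\psi^i$ be exterior multiplication by $x^i$ and $\chi^i$ the contraction with $\chi^i(x^j)=\pi^{ij}$. The algebra $\mathfrak{sp}_{2m}$ acts by $e(x^ix^j)=\psi^i\chi^j+\psi^j\chi^i$. Put $L=\frac12\omega_{ij}\chi^i\chi^j$, and let $W_p=\ker L\cap\bigwedge^pV^*$ be the space of primitive $p$-forms. Then $W_0$ is trivial, $W_1,\dots,W_m$ are the fundamental modules, and $W_{m+1}=0$. The operators
$$
d=\psi^iD_i,\qquad \delta=\chi^iD_i,\qquad\text{where}\quad D_i=\partial_i-\tfrac12h\,\omega_{ij}x^j,
$$
are the de Rham differential and the Koszul--Brylinski differential \cite{bry}, twisted by the prequantum connection \cite{kos}.

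We introduce \emph{types} $t$. Each consists of a quotient $B_t$ of $U(\kk)$, an ideal $\mathfrak c_t\subset B_t$, and an element $R_t$ of $\UU_t=\D\otimes B_t$.
\begin{itemize}
\item For the regular type $t=(s)$, $s\ge2$, we take $B_t=U(\kk_s)$ and $R_t=1$. The ideal $\mathfrak c_t$ is generated by the elements $e(\ell^s)^2$, $\ell\in V^*$.
\item For the exceptional type $t=[p]$, $0\le p\le m$, we take
$$
B_t=\mathfrak c_t=\C[h]\otimes\operatorname{End}W_p,\qquad R_t=d\delta+(m-p+1)h .
$$
\end{itemize}
We check in Lemma \ref{exc} that $R_{[p]}$ preserves primitive forms and commutes with $\Psi(U)$.

If $\q$ is a prime ideal of $U(\kk)^{\otimes r}$, its intersection $\q_i$ with the $i$-th factor is prime. We call $\q$ \emph{admissible} if every $\q_i$ contains some $e(\m^{s+1})$ and differs from the augmentation ideal. In this case there is exactly one type $t_i$ such that $\q_i$ is the preimage of an ideal of $B_{t_i}$ not containing $\mathfrak c_{t_i}$, see Section \ref{reg}. Put
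$$
P(\q)=\big\{u\in U:\ \Psi^{\otimes r}(\Delta u)\,(R_{t_1}\otimes\dots\otimes R_{t_r})=0\ \text{ in }\ \D^{\otimes r}\otimes (U(\kk)^{\otimes r}/\q)\big\}.
$$
For $r=0$ this means $U_+$. The next two theorems are our main results.

\begin{Theorem}\label{t3}
The map $\q\mapsto P(\q)$ induces a bijection between $S_r$-orbits of admissible primes of $U(\kk)^{\otimes r}$ and primes of $U$ of rank $r$. Thus the prime ideals of $U$ are $0$, the ideals $(\z-\gamma)$, and the ideals $P(\q)$.
\end{Theorem}

Let $M$ be a non-trivial simple module over some $\kk_s$, and let $t$ be the type of its annihilator. For a point $\xi\in V$ with maximal ideal $\m_\xi$, define the $\p$-module
$$
\mathcal L_\xi(M)=R_t\big((\D/\D\m_\xi)\otimes M\big).
$$
For admissible primitive ideals $\q_1,\dots,\q_r$ of $U(\kk)$, let $P(\q_1,\dots,\q_r)=P(\q)$, where $\q$ is the kernel of $U(\kk)^{\otimes r}\to\bigotimes_iU(\kk)/\q_i$.

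\begin{Theorem}\label{t4}
The primitive ideals of $U$ are the ideals $(\z-\gamma)$ and the ideals $P(\q_1,\dots,\q_r)$, where $\{\q_1,\dots,\q_r\}$ runs over all finite multisets of admissible primitive ideals of $U(\kk)$. There are no repetitions in this list.

If $\q_i$ is the annihilator of a simple module $M_i$ and the points $\xi_i$ are distinct, then $\mathcal L_{\xi_1}(M_1)\otimes\dots\otimes\mathcal L_{\xi_r}(M_r)$ is a simple $\p$-module with annihilator $P(\q_1,\dots,\q_r)$.
\end{Theorem}

\section{Applications to Hamiltonian vector fields}

Modulo a primitive ideal of $U(\kk)$, the central element $h$ is a scalar. We call it the \emph{charge} of the ideal.

\begin{Theorem}\label{t5}
The zero ideal of $U(H_{2m})$ is primitive. The non-zero prime ideals are the images of the $P(\q)$ with $h^{(1)}+\dots+h^{(r)}\in\q$. The non-zero primitive ideals correspond bijectively to finite multisets of admissible primitive ideals of $U(\kk)$ with total charge zero.
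\end{Theorem}

For example, let $\lambda_1,\dots,\lambda_r$ be non-zero numbers with sum zero, and let $M_i$ be the one-dimensional module of charge $\lambda_i$. The corresponding primitive ideal is the kernel of
$$
U(H_{2m})\to\D^{\otimes r},\qquad f\mapsto\sum_{i=1}^r\Big(X_f+\lambda_i\big(f-\tfrac12x^j\partial_jf\big)\Big)^{(i)} .
$$
On the plane, this is the prequantisation of a system of point vortices with strengths $\lambda_i$, see \cite{mw}. By Theorem \ref{t4}, the kernel determines the multiset of strengths. In particular, it is not the annihilator of a tensor product of modules $\mathcal L_\xi(M)$ that are themselves $H_{2m}$-modules.

\medskip

In the proofs we use two standard facts without comment. A simple module over a $\C$-algebra of countable dimension has only scalar endomorphisms, so outer tensor products of such modules are simple. Since $\D^{\otimes r}$ is central simple, $\mathfrak a\mapsto\D^{\otimes r}\otimes\mathfrak a$ is a bijection between the ideals of any algebra $B$ and those of $\D^{\otimes r}\otimes B$, and it matches primes with primes. The case $r=0$ is trivial throughout, and we omit it.

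\section{Proof of Theorem \ref{t1}}

We write $\Sym=\sum_{w\in S_r}w$. The following lemma is also the main tool for Theorem \ref{t2}.

\begin{Lemma}\label{cut}
Fix $r$ and $s$. Let $y=v_0\Delta(u_1)v_1\cdots\Delta(u_q)v_q$, where $q\ge0$, $u_j\in U$ and $v_j\in U^{\otimes r}$. For $k$ large enough and all $F\in I_r^k$,
\begin{equation}\label{cut1}
\Sym\big(T_r(F)\,y\big)\in\Delta(Uu_1U\cdots u_qU)+Z_{r,s}.
\end{equation}
Moreover, for $k$ large enough and all $F\in I_r^k$,
\begin{equation}\label{cut2}
\Delta\Theta_r(F)\equiv\Sym T_r(F)\pmod{Z_{r,s}},\qquad \Delta\Theta_{r+1}(I_{r+1}^k)\subset Z_{r,s}.
\end{equation}
\end{Lemma}

\begin{proof}
By linearity, we may assume that each $v_j$ is a product of elements $T(g)^{(i)}$. List all these factors from left to right as $T(g_{r+1})^{(\sigma(r+1))},\dots,T(g_n)^{(\sigma(n))}$. Put $\sigma(i)=i$ for $i\le r$, and $g=g_{r+1}(x_{r+1})\cdots g_n(x_n)$.

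For any map $\tau:\{1,\dots,n\}\to\{1,\dots,r\}$ define $\Phi_\tau:\OO_n\to U^{\otimes r}$ by sending $f_1\otimes\dots\otimes f_n$ to the product $T(f_1)^{(\tau(1))}\cdots T(f_n)^{(\tau(n))}$, with the elements $\Delta(u_j)$ inserted at their original places. Then
$$
\Phi_\sigma(Fg)=T_r(F)y,\qquad \Phi_{w\sigma}=w\Phi_\sigma,\qquad \sum_\tau\Phi_\tau(G)\in\Delta(Uu_1U\cdots u_qU)
$$
for all $G\in\OO_n$.

Let $\mathfrak i_\tau$ be the ideal of the subspace $V_\tau=\{(x_{\tau(1)},\dots,x_{\tau(n)})\}\subset V^n$. Apply $\Psi_{(s)}^{\otimes r}$ to $\Phi_\tau(G)$ and move the functions to the left. By \eqref{psi}, the result depends only on the restrictions to $V_\tau$ of derivatives of $G$ of bounded order. So there is an $N$ with
\begin{equation}\label{local}
\Phi_\tau(\mathfrak i_\tau^N)\subset Z_{r,s}\quad\text{for all }\tau.
\end{equation}
If the first $r$ components of a point of $V_\sigma\cap V_\tau$ are distinct, then the fibres of $\tau$ refine the $r$ fibres of $\sigma$, and hence $\tau\in S_r\sigma$. By the Nullstellensatz, for large $k$ every $F\in I_r^k$ can therefore be written in $\OO_n$ as
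\begin{equation}\label{dec}
F=F'+F'',\qquad F'\in\bigcap_{\tau\notin S_r\sigma}\mathfrak i_\tau^N,\qquad F''\in\mathfrak i_\sigma^N.
\end{equation}
Then $\sum_\tau\Phi_\tau(F'g)\equiv\Sym\Phi_\sigma(Fg)$ modulo $Z_{r,s}$, which proves \eqref{cut1}. Both statements in \eqref{cut2} follow from \eqref{local} with $n=r$ and $n=r+1$, because $V_\tau$ lies in the big diagonal unless $\tau$ is injective.
\end{proof}

Let $P$ be a prime ideal different from $0$ and from all $(\z-\gamma)$. Then $P$ is not generated by $P\cap\C[\z]$. By the PBW theorem, for some $n\ge1$ it contains an element
$$
u_0=\sum_j\phi_j(\z)\,\Theta_n(F_j)+u',\qquad u'\in\sum_{n'<n}\C[\z]\,\Theta_{n'}(\OO_{n'}),
$$
where the $F_j\in\m^{\otimes n}$ are symmetric and linearly independent, and $\phi_1(\z)\notin P$.

The adjoint module $A$ is obtained from \eqref{psi} by letting $\kk$ act trivially, so $Z_{n,2}$ kills $\OO_n$. Let $Y\subset\OO_n$ be the span of tensors having a constant factor. It is killed by $U_+^{\otimes n}$, and $\OO_n/Y=H_{2m}^{\otimes n}$ is a simple $U^{\otimes n}$-module. Fix $0\ne\ell\in V^*$. By the density theorem, there is $v\in U^{\otimes n}$ such that, modulo $Y$, we have $vF_1\equiv\ell^{\otimes n}$ and $vF_j\equiv0$ for $j>1$.

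For large $k$ and $G\in I_n^k$, Lemma \ref{cut} gives $u\in U$ acting on $\OO_n$ as $\Sym(T_n(G)v)$. This $u$ kills $Y$, and hence all $\OO_{n'}$ with $n'<n$. With $\partial_\ell=\{\cdot,\ell\}$ we obtain
$$
(\ad u)\,u_0=\phi_1(\z)\,\Theta_n\big(\Sym(\partial_\ell^{(1)}\cdots\partial_\ell^{(n)}G)\big)\in P.
$$
The central factor $\phi_1(\z)$ can be dropped, since $P$ is prime.

The polynomial $g_\ell=\prod_{i<j}\ell(x_i-x_j)\in I_n$ is killed by every $\partial_\ell^{(i)}$. Thus $\partial_\ell^{(1)}\cdots\partial_\ell^{(n)}$ maps the ideal $g_\ell^k\OO_n$ onto itself, and $\Theta_n\circ\Sym$ maps this ideal into $P$. Here $k$ depends on $\ell$. The common zeros of all $g_\ell$ form the big diagonal, so the sum of these ideals contains $I_n^{k'}$ for some $k'\ge3$. Finally, $\Theta_n\circ\Sym=n!\,\Theta_n$ on $I_n^3$: transposing two adjacent factors produces a Poisson bracket, which involves only second derivatives on a diagonal. Hence $\Theta_n(I_n^{k'})\subset P$, and $P$ has finite rank.

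Now fix $\gamma$. The subalgebra $\C[\ell]\subset\p$ is abelian, so
$$
f(\ell)\mapsto\int_0^1f(t)\,dt+(\gamma-1)f(0)
$$
is a character of it. Take a simple quotient of the induced $\p$-module. For $F=g_\ell^{2k}\prod_i\ell(x_i)\in I_n^k$, the element $\Theta_n(F)$ multiplies the generator by
$$
\int_{[0,1]^n}\prod_it_i\prod_{i<j}(t_i-t_j)^{2k}\,dt>0.
$$
So the annihilator of this module has infinite rank. It contains $\z-\gamma$ and therefore equals $(\z-\gamma)$. It follows that $0$ has infinite rank too. It is not primitive, since $\z$ acts by a scalar on every simple module. \qed

\section{Proof of Theorem \ref{t2}}

\begin{Lemma}\label{cover}
A prime ideal $P$ of rank $r$ contains $\Delta^{-1}(Z_{r,s})$ for some $s$.
\end{Lemma}

\begin{proof}
Choose $k\ge3$ with $\Theta_{r+1}(I_{r+1}^k)\subset P$, and put $s=k-1$. Let $\mathcal H=\OO_r\#U$ be the smash product for the diagonal action. Embed $\OO_{r+1}=\OO_r\otimes A$ in $\mathcal H$ by $g\otimes f\mapsto gT(f)$. Let $\mathfrak j\subset\OO_{r+1}$ be the product of the $k$-th powers of the ideals of $\{x_{r+1}=x_i\}$, $i\le r$. Let $\bar{\mathcal H}$ be the quotient of $\mathcal H$ by the two-sided ideal generated by $\mathfrak j$.

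The map $\Psi_{(s)}^{\otimes r}\Delta$ extends to a homomorphism $\mathcal H\to\UU_{(s)}^{\otimes r}$ that is the identity on $\OO_r$. It sends $G\in\OO_{r+1}$ to
$$
\sum_{i=1}^r\sum_{|\alpha|\le s}\frac1{\alpha!}\,\big(\partial_{x_{r+1}}^\alpha G\big)\big|_{x_{r+1}=x_i}\;e_\alpha^{(i)},
$$
so it factors through $\bar{\mathcal H}$.

Let $0\ne g\in I_r$. Since $\ad g$ is locally nilpotent, we can invert $g$ in both algebras. By the Chinese remainder theorem, $(\OO_{r+1}/\mathfrak j)[g^{-1}]$ is a free $\OO_r[g^{-1}]$-module with a basis that is mapped to the elements $e_\alpha^{(i)}$. Ordered monomials in this basis span $\bar{\mathcal H}[g^{-1}]$ over $\OO_r[g^{-1}]$, and their images are linearly independent by the PBW theorem. Thus the localised homomorphism is injective.

Now let $\Delta u\in Z_{r,s}$. Then, in $\bar{\mathcal H}$, the element $u$ is killed on the right by a power of each $g\in I_r$. Hence $uI_r^j=0$ in $\bar{\mathcal H}$ for some $j$.

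Consider the $\mathcal H$-module $\mathcal N=I_r^k\otimes U/P$. Here $\OO_r$ acts on the first factor, and $\p$ acts on both factors, on the second by left multiplication. The map
$$
\mu:\mathcal N\to U/P,\qquad\mu(F\otimes b)=\Theta_r(F)\,b
$$
is $U$-linear, so $\mathcal N_0=\{v:\mu(\OO_rv)=0\}$ is an $\mathcal H$-submodule. The first derivatives of $G\in\mathfrak j$ vanish at $x_{r+1}=x_i$, and therefore
$$
\mu\big(G\cdot(F\otimes b)\big)=\Theta_{r+1}(FG)\,b=0,
$$
because $FG\in I_{r+1}^k$. Thus $\mathcal N/\mathcal N_0$ is an $\bar{\mathcal H}$-module. Applying $uI_r^j$ to $I_r^k\otimes1$, we get $u\,\Theta_r(I_r^{j+k})\subset P$. Since $P$ is prime of rank $r$, this gives $u\in P$.
\end{proof}

\begin{Lemma}\label{sep}
Let $Q\subset U^{\otimes r}$ be an admissible prime and $y\in U^{\otimes r}$. If $\Sym(T_r(F)y)\in Q$ for some $k$ and all $F\in I_r^k$, then $y\in Q$.
\end{Lemma}

\begin{proof}
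We first show that the subspace
$$
\tilde Q=\{v\in U^{\otimes r}:\ T_r(I_r^j)\,v\subset Q\text{ for some }j\}
$$
equals $Q$. The derivations $\ad T(\ell)^{(i)}$, $\ell\in V^*$, commute, are locally nilpotent, and act on $T_r(F)$ by differentiating $F$. They preserve $Q$ and $\tilde Q$. If $\tilde Q\ne Q$, they have a common null vector $v\ne0$ in $\tilde Q/Q$. The space $\{F:T_r(F)v=0\}$ is then stable under all partial derivatives, and so under translations of $V^r$. It contains the sum of all translates of some $I_r^j$, which is $\OO_r$. Hence $U_+^{\otimes r}v=0$. This is impossible, as $Q$ is an admissible prime.

Let $Z_{r,s}\subset Q$. For $w\in S_r$ define $\Phi_w:\OO_{2r}\to U^{\otimes r}$ by
$$
\Phi_w(G\otimes F)=T_r(G)\,w\big(T_r(F)y\big).
$$
By assumption, $\sum_w\Phi_w$ maps $\OO_r\otimes I_r^k$ into $Q$. As in \eqref{local}, $\Phi_w(\mathfrak i_w^N)\subset Z_{r,s}$ for large $N$, where $\mathfrak i_w$ is the ideal of $\{(x_1,\dots,x_r,x_{w(1)},\dots,x_{w(r)})\}$. Different such subspaces meet only over the big diagonal. So, as in \eqref{dec}, for large $j$ and $G\in I_r^j$ we have $G\otimes1=G'+G''$ with $G'\in\bigcap_{w\ne1}\mathfrak i_w^N$ and $G''\in\mathfrak i_1^N$. For $F\in I_r^k$ it follows that, modulo $Z_{r,s}$,
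$$
T_r(G)\,T_r(F)\,y\equiv\sum_w\Phi_w\big(G'\,(1\otimes F)\big)\in Q.
$$
Using $\tilde Q=Q$ twice, we get first $T_r(F)y\in Q$ and then $y\in Q$.
\end{proof}

We now prove the theorem in four steps.

\emph{The map is well defined.} Let $Q$ be admissible and $P=\Delta^{-1}(Q)$. Suppose that $u_1Uu_2\subset P$. By \eqref{cut1} and Lemma \ref{sep}, $\Delta(u_1)v\Delta(u_2)\in Q$ for every $v\in U^{\otimes r}$. So $u_1$ or $u_2$ lies in $P$, and $P$ is prime. By \eqref{cut2} and Lemma \ref{sep} with $y=1$, its rank is $r$.

\emph{Its fibres are orbits.} The map is constant on orbits, since the image of $\Delta$ consists of symmetric tensors. Let $\Delta^{-1}(Q)=\Delta^{-1}(Q')$ and $Z_{r,s}\subset Q\cap Q'$. Take $y\in\bigcap_wwQ$. For large $k$ and $F\in I_r^k$, the element $\Sym(T_r(F)y)$ lies in $Q$ and in $\Delta(U)+Z_{r,s}$, hence in $Q'$. By Lemma \ref{sep}, $y\in Q'$. Thus $wQ\subset Q'$ for some $w$. Likewise $w'Q'\subset Q$ for some $w'$. Since $w'w$ has finite order, $wQ=Q'$.

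\emph{It is surjective.} Let $P$ be prime of rank $r$, and take $s$ from Lemma \ref{cover}. Let $P^e$ be the ideal of $U^{\otimes r}$ generated by $\Delta(P)$ and $Z_{r,s}$. If $\Delta u\in P^e$, then Lemma \ref{cut} gives, for large $k$ and $F\in I_r^k$,
$$
\Delta\big(\Theta_r(F)u\big)\in\Sym\big(T_r(F)\Delta u\big)+Z_{r,s}\subset\Delta(P)+Z_{r,s}.
$$
Hence $\Theta_r(I_r^k)u\subset P$, and $u\in P$. So $\Delta^{-1}(P^e)=P$. By Zorn's lemma there is an ideal $Q\supset P^e$ maximal subject to $\Delta^{-1}(Q)=P$. It is prime because $P$ is. It does not contain $U_+^{\otimes r}$, since otherwise $P$ would have rank less than $r$ by \eqref{cut2}.

\emph{Primitivity.} Let $P$ be the annihilator of $U/\mathfrak l$, where $\mathfrak l$ is a maximal left ideal. Suppose that $1\in U^{\otimes r}\Delta(\mathfrak l)+P^e$. Multiplying on the left by $T_r(F)$ and symmetrising, we get from Lemma \ref{cut} that $\Theta_r(I_r^k)\subset\mathfrak l$ for large $k$. Then the two-sided ideal $U\Theta_r(I_r^k)$ lies in $P$, a contradiction. So $U^{\otimes r}\Delta(\mathfrak l)+P^e$ lies in a maximal left ideal $\mathfrak l'$, and $\Delta^{-1}(\mathfrak l')=\mathfrak l$. The annihilator $Q$ of $U^{\otimes r}/\mathfrak l'$ is primitive, contains $P^e$, and satisfies $\Delta^{-1}(Q)=P$. As above, it is admissible. All other admissible primes over $P$ are its permutations. \qed

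\section{Proof of Theorem \ref{t3}}

For a type $t$, let $\Psi_t:U\to\UU_t$ be the map induced by $\Psi$. Put
$$
\CC_t=\D\otimes\mathfrak c_t,\qquad \Pi_t(u)=\Psi_t(u)R_t,\qquad K_t=\ker\Pi_t,\qquad J_t=\Pi_t^{-1}(R_t\CC_tR_t).
$$
Once we know that $R_t$ commutes with $\Psi_t(U)$, both $K_t$ and $J_t$ are ideals of $U$. Our first aim is the inclusion
\begin{equation}\label{cond}
R_t\,\CC_t\,R_t\subset\Pi_t(U_+).
\end{equation}
Taylor's formula and \eqref{psi} give $e_\alpha=\sum_{\beta\le\alpha}\binom\alpha\beta(-x)^{\alpha-\beta}\Psi(T(x^\beta))$. So $\UU$ is generated by $A$ and $\Psi(U)$. Since $[\Psi(T(f)),g]=\{f,g\}$, we have
\begin{equation}\label{gen}
\UU=\Psi(U)\,A .
\end{equation}

\subsection{Regular types}\label{reg}

\begin{Lemma}\label{regular}
For $s\ge3$, the kernel of $B_{(s)}\to B_{(s-1)}$ contains $\mathfrak c_{(s)}$ and is nilpotent modulo $\mathfrak c_{(s)}$. Furthermore, $B_{(2)}/\mathfrak c_{(2)}=\prod_{p=0}^mB_{[p]}$. The inclusion \eqref{cond} holds for all regular types.
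\end{Lemma}

\begin{proof}
For $s\ge3$, the ideal $\m^s/\m^{s+1}$ of $\kk_s$ is abelian and has a basis of elements $\ell^s$. This gives the first claim.

The algebra $\mathfrak{sp}_{2m}$ has a basis of elements $\ell^2$, which are long root vectors. So the quotient of $U(\mathfrak{sp}_{2m})$ by all $e(\ell^2)^2$ is finite-dimensional, and it is semisimple by Weyl's theorem. A long root vector has square zero on a finite-dimensional simple module exactly when the highest weight is zero or fundamental. This gives the second claim.

In $\UU_{(s)}$ we have
$$
\Psi\big(T(f)T(g)\big)=\sum_{|\alpha|,|\beta|\le s}\frac{\partial^\alpha f\,\partial^\beta g}{\alpha!\,\beta!}\,e_\alpha e_\beta+\sum_{|\beta|\le s}\frac{\{f,\partial^\beta g\}}{\beta!}\,e_\beta .
$$
Apply this bilinear formula to $G=f(x_1)\,\ell(x_1-x_2)^{2s}$, which vanishes to order $2s$ on the diagonal. The second sum has order at most $s+2$. It could contribute only for $s=2$, and then it carries the factor $\{\ell,\ell\}=0$. Therefore
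$$
\Psi_{(s)}\big(\Theta_2(G)\big)=(-1)^s\binom{2s}{s}\,f\,e(\ell^s)^2 .
$$
By \eqref{gen}, $\Psi_{(s)}(U_+)$ contains the left ideal of $\UU_{(s)}$ generated by the $e(\ell^s)^2$. The span of these elements is invariant under $\mathfrak{sp}_{2m}$ and commutes with $h$ and $e(\m^3)$. So this left ideal is two-sided and equals $\CC_{(s)}$.
\end{proof}

The first two claims show that each admissible prime of $U(\kk)$ has exactly one type.

\subsection{Exceptional types}

We abbreviate $R_p=R_{[p]}$ and $\nu_p=m-p+1$. In this subsection $h$ is an indeterminate, so it can be cancelled. Functions are regarded as operators of multiplication.

\begin{Lemma}\label{exc}
The operators $d$ and $\delta$ commute with $\Psi(U)$. The operators $\delta$, $R_p$ and $dR_p$ send primitive forms to primitive forms. On primitive forms,
\begin{gather}
\delta R_p=0,\qquad R_p^2=\nu_phR_p,\qquad R_p\delta=\nu_ph\,\delta, \label{rel}\\
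\Psi(T(f))\,R_p=R_p\,f\,R_p+\delta\,f\,d\,R_p. \label{cartan}
\end{gather}
\end{Lemma}

\begin{proof}
Let $\mathsf N=\omega_{ij}\psi^i\chi^j$, which acts on $p$-forms as $p$. From $[D_i,D_j]=h\omega_{ij}$ and $\chi^i\psi^j+\psi^j\chi^i=\pi^{ij}$ we get
$$
d\delta+\delta d=h(\mathsf N-m),\qquad\delta^2=hL,\qquad[d^2,\chi^i]=-h\psi^i,\qquad[L,d]=\delta,\qquad[L,\delta]=0.
$$
Put $\iota=[\delta,f]=(\partial_jf)\chi^j$. Then \eqref{psi} reads
$$
\Psi(T(f))=hf+(\partial_if)\,\pi^{ij}D_j+(\partial_i\partial_jf)\,\psi^i\chi^j=hf+d\iota+\iota d .
$$
Its commutator with $d$ is $h[d,f]+[d^2,\iota]=0$. Since $\delta\iota+\iota\delta=[\delta^2,f]=0$, its commutator with $\delta$ is $h\iota+h[\mathsf N,\iota]=0$.

The relations $[L,\delta]=0$ and $Ld\delta=(d\delta+h)L$ show that $\delta$ and $R_p$ preserve primitivity. On primitive $p$-forms we have $\delta^2=0$ and $\delta d\delta=-\nu_ph\delta$. This gives \eqref{rel}. Next, $LdR_p=\delta R_p=0$, and $\delta dR_p=(1-\nu_p)hR_p$. Substituting these into
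$$
\Psi(T(f))R_p=(hf+d\,\delta\,f-d\,f\,\delta+\delta\,f\,d-f\,\delta\,d)R_p
$$
yields \eqref{cartan}.
\end{proof}

Write $u\in U_+$ as $\sum_ju_jT(g_j)$, and let $\eta_p$ be the image of $\sum_j\Psi(u_j)g_j$ in $\UU_{[p]}$. Put $\eta_{m+1}=0$. By Lemma \ref{exc},
\begin{equation}\label{eta}
\Pi_{[p]}(u)=R_p\,\eta_p\,R_p+\delta\,\eta_{p+1}\,d\,R_p .
\end{equation}
By \eqref{gen} and Lemma \ref{regular}, every tuple $(\eta_0,\dots,\eta_m)$ occurs. Let $E_p$ be the space of those $u\in U_+$ that have an expression with $\eta_j=0$ for all $j\ne p$. Then $\Pi_{[p]}(E_p)=R_p\,\UU_{[p]}R_p$, which proves \eqref{cond}. We also obtain
\begin{equation}\label{E}
U_+=\sum_{p=0}^mE_p,\qquad J_{[p]}=E_p+K_{[p]},\qquad E_j\subset K_{[p]}\quad\text{for }j\ne p,\,p+1 .
\end{equation}

\subsection{The type of a prime ideal}

We say that a prime $Q\subset U$ \emph{has type $t$} if $K_t\subset Q$ and $J_t\not\subset Q$.

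\begin{Lemma}\label{type}
A prime ideal of $U$ has a type if and only if it is admissible. The type is unique.
\end{Lemma}

\begin{proof}
Every $K_t$ contains some $K_{(s)}=Z_{1,s}$, and $J_t\subset K_t+U_+$ by \eqref{cond}. So a prime with a type is admissible.

If $t$ is exceptional, or $t=(s')$ with $s'<s$, then $J_{(s)}\subset K_t$. If $p<p'$, then $J_{[p]}\subset K_{[p]}+K_{[p']}$ by \eqref{E}. This proves uniqueness.

Let $Q$ be admissible, and suppose that it has no regular type. Take the least $s\ge2$ with $K_{(s)}\subset Q$. Then $J_{(s)}\subset Q$. For $s\ge3$ a power of $K_{(s-1)}$ lies in $J_{(s)}$ by Lemma \ref{regular}, so $s=2$.

Let $u\in\bigcap_pK_{[p]}$. By the last identity in \eqref{rel}, $\Psi(u)\delta=0$ on primitive forms. Hence $\nu_ph\Psi_{[p]}(u)=\Psi(u)R_p-d\,\Psi(u)\delta=0$ for all $p$, that is, $u\in J_{(2)}$. Therefore $Q$ contains some $K_{[p]}$. We take the largest such $p$ and claim that $Q$ has type $[p]$.

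Suppose that $J_{[p]}\subset Q$. Then $\z\in Q$, because $\Pi_{[p]}(\z)=hR_p=\nu_p^{-1}R_p^2$. By \eqref{E}, $p<m$ and there is $u'\in E_{p+1}\setminus Q$. Let $\eta$ be its component in $\UU_{[p+1]}$, so that $\Psi(u')R_p=\delta\,\eta\,d\,R_p$. Multiplying on the right by $\delta$ and using \eqref{rel}, we get $\Psi(u')\delta=\delta\,\eta\,d\delta$ on primitive $(p+1)$-forms. For $u\in K_{[p+1]}$ we have $d\delta\,\Psi(u)=-\nu_{p+1}h\Psi(u)$ on these forms. Hence
$$
\Pi_{[p]}(u'uu')=\delta\,\eta\,d\delta\,\Psi(u)\,\eta\,d\,R_p=-\nu_{p+1}h\;\delta\,\eta\Psi(u)\eta\,d\,R_p .
$$
By \eqref{eta}, this lies in $\Pi_{[p]}(\z E_{p+1})$. Thus $u'K_{[p+1]}u'\subset Q$, and $K_{[p+1]}\subset Q$. This contradicts the choice of $p$.
\end{proof}

\subsection{End of the proof}

Fix types $t_1,\dots,t_r$. Let $B$, $\mathfrak c$, $\CC$, $R$ and $\Pi$ be the tensor products of the corresponding objects. Put $K=\ker\Pi$ and $J=\Pi^{-1}(R\CC R)$. For an ideal $\mathfrak a\subset B$, write
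$$
\tilde{\mathfrak a}=\D^{\otimes r}\otimes\mathfrak a,\qquad\mathfrak a^\flat=\Pi^{-1}(\tilde{\mathfrak a}).
$$
Then $\mathfrak a^\flat$ is an ideal of $U^{\otimes r}$. The ideal $K$ is generated by the $K_{t_i}^{(i)}$. By \eqref{cond}, $\Pi(J)=R\CC R$ and $J=K+\bigotimes_iJ_{t_i}$.

A prime ideal of a tensor product of algebras contains a tensor product of subspaces only if it contains one of these subspaces. So, by Lemma \ref{type}, the admissible primes $Q\subset U^{\otimes r}$ whose intersections with the factors have types $t_i$ are exactly the primes with
\begin{equation}\label{Qc}
K\subset Q,\qquad J\not\subset Q.
\end{equation}
For $p\ge1$, the principal symbol of $R_p$ is $\ell\mapsto\frac12e(\ell^2)$. It is non-zero and independent of $h$, so $R_p$ generates the unit ideal of $\UU_{[p]}$. Also $R_0=(m+1)h$. Hence the admissible primes of $U(\kk)^{\otimes r}$ with types $t_i$ are exactly the preimages of the primes $\q\subset B$ with
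\begin{equation}\label{qc}
R\CC R\not\subset\tilde\q .
\end{equation}
By definition, $P(\q)=\Delta^{-1}(\q^\flat)$, and the construction respects permutations. By Theorem \ref{t2}, it remains to prove the following lemma.

\begin{Lemma}
The map $\q\mapsto\q^\flat$ is a bijection between the primes \eqref{qc} and the primes \eqref{Qc}.
\end{Lemma}

\begin{proof}
Let $j,j'\in J$, with $\Pi(j)=RaR$, $\Pi(j')=Ra'R$ and $a,a'\in\CC$. Since $R$ commutes with the image of $U^{\otimes r}$, for all $v,v'\in U^{\otimes r}$ we have
\begin{equation}\label{sand}
\Pi(vjv')=\Pi(v)\,a\,\Pi(v'),\qquad\Pi(jvj')=Ra\,\Pi(v)\,a'R .
\end{equation}

Let $\q$ satisfy \eqref{qc}. Then $\q^\flat$ satisfies \eqref{Qc}. If $vU^{\otimes r}v'\subset\q^\flat$, then $\Pi(v)\,\CC\,\Pi(v')\subset\tilde\q$ by \eqref{sand}. So $v$ or $v'$ lies in $\q^\flat$, and $\q^\flat$ is prime.

If $\q'$ also satisfies \eqref{qc} and $\q^\flat=\q'^{\,\flat}$, then $R\,\CC\,\tilde\q\,R\subset\Pi(\q^\flat)\subset\tilde\q'$. Hence $\q\subset\q'$, and $\q=\q'$ by symmetry.

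Let $Q$ satisfy \eqref{Qc}, and let $\tilde{\mathfrak a}$ be the ideal generated by $\Pi(Q)$. For $v\in\mathfrak a^\flat$, the second identity in \eqref{sand} gives $\Pi(JvJ)\subset R\,\CC\,\Pi(Q)\,\CC R\subset\Pi(Q)$. So $JvJ\subset Q$, and $v\in Q$. Thus $\mathfrak a^\flat=Q$. Choose an ideal $\q\supset\mathfrak a$ maximal subject to $\q^\flat=Q$. The first identity in \eqref{sand} gives $\mathfrak b_1^\flat J\,\mathfrak b_2^\flat\subset(\mathfrak b_1\mathfrak b_2)^\flat$ for any ideals $\mathfrak b_1,\mathfrak b_2$ of $B$. Hence $\q$ is prime. It satisfies \eqref{qc}, because $J\not\subset Q$.
\end{proof}

\section{Proof of Theorems \ref{t4} and \ref{t5}}

We use the theorem of Dixmier and Moeglin \cite{dix77,moe}: for a finite-dimensional complex Lie algebra $\mathfrak g$, a prime $\q\subset U(\mathfrak g)$ is primitive if and only if the ring of fractions of $U(\mathfrak g)/\q$ has centre $\C$. The next lemma is standard, cf.\ \cite{emo}.

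\begin{Lemma}\label{rat}
\begin{enumerate}
\item Let $M$ be a simple module over a $\C$-algebra $S$ of countable dimension, $J$ an ideal with $JM\ne0$, and $\phi:J\to S$ a bimodule map. Then there is $\lambda\in\C$ such that $(\phi(j)-\lambda j)M=0$ for all $j\in J$.
\item If $\mathfrak g_1,\mathfrak g_2$ are finite-dimensional, every primitive ideal of $U(\mathfrak g_1)\otimes U(\mathfrak g_2)$ has the form $\q_1\otimes U(\mathfrak g_2)+U(\mathfrak g_1)\otimes\q_2$ with $\q_1,\q_2$ primitive.
\end{enumerate}
\end{Lemma}

\begin{proof}
If $\sum j_iv_i=0$ in $M$, then $j\sum\phi(j_i)v_i=\phi(j)\sum j_iv_i=0$ for all $j\in J$. So $\sum j_iv_i\mapsto\sum\phi(j_i)v_i$ is a well-defined endomorphism of $M=JM$. It is a scalar, which proves (1).

For (2), let $\q$ be primitive, $\q_i=\q\cap U(\mathfrak g_i)$ and $S_i=U(\mathfrak g_i)/\q_i$. Multiplication by a central fraction of $S_1$ maps some non-zero ideal $\mathfrak b\subset S_1$ into $S_1$. By (1), applied to $\mathfrak b\otimes S_2\subset S_1\otimes S_2$, this fraction is a scalar. So $\q_1$ is primitive, and likewise $\q_2$.

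Suppose that the image of $\q$ in $S_1\otimes S_2$ contains a non-zero element $\sum_{i\le n}a_i\otimes b_i$, with $n$ minimal. By minimality, $a_1\mapsto a_i$ extends to a bimodule map $S_1a_1S_1\to S_1$, which is a scalar by (1). Thus $n=1$. Since $\q$ is prime, its image contains $a_1\otimes1$ or $1\otimes b_1$, a contradiction.
\end{proof}

Let $P$ be a primitive ideal of rank $r$. By Theorems \ref{t2} and \ref{t3}, $P=P(\q)$ and the algebra $S=U^{\otimes r}/\q^\flat$ is primitive. The map $\Pi$ embeds $S$ in $\D^{\otimes r}\otimes (B/\q)$ as a $U^{\otimes r}$-bimodule.

Let $\zeta$ be a central fraction of $B/\q$. Choose a non-zero ideal $\mathfrak b\subset B/\q$ such that both $\mathfrak b$ and $\zeta\mathfrak b$ lie in the image of $\mathfrak c$. By \eqref{cond} and \eqref{qc}, $R\,\tilde{\mathfrak b}\,R$ is the image of a non-zero ideal of $S$, and multiplication by $\zeta$ is a bimodule map from this ideal to $S$. By Lemma \ref{rat}(1), $(\zeta-\lambda)R\,\tilde{\mathfrak b}\,R=0$ for some $\lambda\in\C$. Central fractions form a field, so $\zeta=\lambda$. Thus $\q$ is primitive. By Lemma \ref{rat}(2), $P=P(\q_1,\dots,\q_r)$ with all $\q_i$ primitive.

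Conversely, let $M$ be a non-trivial simple $\kk_s$-module whose annihilator has type $t$. Then $\mathcal M=(\D/\D\m_\xi)\otimes M$ is a simple $\UU_t$-module, and neither $R_t$ nor $\CC_t$ kills it. If $v=R_tv'\ne0$, then \eqref{cond} gives
$$
Uv=\Pi_t(U)v'\supset R_t\,\CC_t\,v=R_t\mathcal M .
$$
So $\mathcal L_\xi(M)$ is simple. By \eqref{psi}, each of its vectors is killed by $T(\m_\xi^k)$ for large $k$.

Now let the points $\xi_1,\dots,\xi_r$ be distinct. A polynomial can have arbitrary finite jets at these points. Hence every $\p$-submodule of $\bigotimes_i\mathcal L_{\xi_i}(M_i)$ is a $U^{\otimes r}$-submodule, and this tensor product is a simple $\p$-module. An element $u$ kills it if and only if $\Pi(\Delta u)$ kills $\bigotimes_i\mathcal M_i$. This means that $u\in P(\q_1,\dots,\q_r)$.

There are no repetitions by Theorem \ref{t3}, and the ideals of infinite rank are covered by Theorem \ref{t1}. This proves Theorem \ref{t4}.

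Finally, $U(H_{2m})=U/(\z)$ and $\Pi(\Delta\z)=(h^{(1)}+\dots+h^{(r)})R$. The first factor is central, and $R\notin\tilde\q$. So $\z\in P(\q)$ if and only if $h^{(1)}+\dots+h^{(r)}\in\q$. Theorem \ref{t5} now follows from Theorems \ref{t3} and \ref{t4}. \qed

\end{document}
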